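\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\br}{\mathbb{R}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\ce}{\mathsf{E}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\step}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\sch}[1]{\lVert #1\rVert_{\mathrm S}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Sharp operator-valued shift and $T(1)$ estimates]{Sharp forms of the operator-valued dyadic shift estimate and the $T(1)$ theorem}
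\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the kernel regularity needed in the operator-valued $T(1)$ theorem. On any infinite-dimensional UMD space, the theorem holds for $R$-bounded kernels with modulus of continuity $\omega$ if and only if $\int_0^1\omega(t)\log\log(e^e/t)\,\mathrm{d}t/t<\infty$. In particular, it fails under the Dini condition.

For scalar, symmetric, or convolution kernels, the Dini condition suffices, and so does a weaker integral condition of H\"ormander type. Our bounds are quadratic in the UMD constant, and linear when the kernel is scalar and symmetric.

We also show that, for every $1<p<\infty$, the optimal $L^p$ bound for operator-valued dyadic shifts with parameters $i,j$ on UMD spaces of type $t$ and cotype $q$ is of order $(1+\min\{i,j\})^{1/t-1/q}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

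In this paper we find the optimal form of two estimates of H\"anninen and Hyt\"onen \cite{HH}. One is their bound for operator-valued dyadic shifts, which is linear in the complexity. The other is their $T(1)$ theorem for operator-valued kernels, which assumes H\"older continuity.

We begin with the known results on kernel regularity. These concern moduli of continuity with
\[
\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^\alpha\frac{\mathrm{d}t}{t}<\infty .
\]
The scalar $T(1)$ theorem of David and Journ\'e \cite{DJ} holds with $\alpha=1/2$ by Figiel \cite{Figiel} and Deng, Yan, and Yang \cite{DYY}; see also \cite{GH}. Very recently, Li \cite{Li} reached the Dini condition $\alpha=0$ by an argument based on Plancherel's theorem. For scalar kernels acting on functions with values in a UMD space of type $t$ and cotype $q$, the best exponent known to us is $\alpha=\max\{1/t,1/q'\}\geq 1/2$; see \cite{Figiel,AMV}. Conditions of the same kind are used for operator-valued kernels in \cite[Chapter 12]{HNVW}. For convolution kernels, the UMD-valued theorem of Hyt\"onen and Weis \cite{HW} has a logarithmic weight in H\"ormander's condition.

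Our setting is the following.
\begin{itemize}
\item The exponent $p$ lies in $(1,\infty)$, and $E$ is a real or complex UMD space with constant $\beta:=\beta_p(E)$. Duality pairings are bilinear. Norms of operators acting on functions are taken on $L^p(\br^d;E)$. The constants in $\lesssim$ depend only on $d$ and $p$, unless we say otherwise.
\item The set $\cb\subseteq\cl(E)$ is absolutely convex, strongly closed, and $R$-bounded, with $\cR:=\cR_p(\cb)$. We write $|U|_\cb:=\inf\{\lambda>0:U\in\lambda\cb\}$. Every $R$-bounded family lies in such a set, with at most twice the $R$-bound. Thus the Rademacher estimates of \cite{HH} are ordinary estimates in the norm $|\cdot|_\cb$. For scalar kernels, $\cb$ is the set of scalars of modulus at most one.
\item A dyadic system is written as $\cd=\bigcup_m\cd_m$, where the cubes of generation $m$ have side length $2^{-m}$. The conditional expectation for $\cd_m$ is $\ce_m$. We put $D_m:=\ce_{m+1}-\ce_m$, and $D_I:=1_ID_m$, $D^i_I:=1_ID_{m+i}$ for $I\in\cd_m$.
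\end{itemize}

An \emph{operator-valued dyadic shift} is an operator
\[
S^{ji}=\sum_{K\in\cd}D^j_KA_KD^i_K,\qquad A_Kf(x)=\frac{1_K(x)}{|K|}\int_Ka_K(x,y)f(y)\ud y,
\]
whose kernels $a_K$ take values in $\cb$. It is enough to consider finite sums. By \cite[Theorem 1.2]{HH}, we have $\|S^{ji}\|\leq4(1+\max\{i,j\})\cR\beta^2$. The maximum was later replaced by the minimum \cite{HMV}. Figiel's method lowers the power of the complexity to $1/t-1/q$ when $t\leq p\leq q$; see \cite[Chapter 12]{HNVW}. We obtain both improvements at once, for every $p$, and show that nothing better is true.

\begin{theorem}[Exact growth of dyadic shifts]\label{thm:shift}
Let $1<t\leq2\leq q<\infty$.
\begin{enumerate}
\item[(a)] If $E$ has type $t$ and cotype $q$, then
$\|S^{ji}\|\lesssim_{E,t,q}\cR\,(1+\min\{i,j\})^{1/t-1/q}$.
\item[(b)] The UMD space $E=\ell^t(\ell^q)\oplus\ell^q(\ell^t)$ has type $t$ and cotype $q$. For all $i,j\geq1$ it carries a shift with $\cR\lesssim_{t,q}1$ and $\|S^{ji}\|\geq\frac12\min\{i,j\}^{1/t-1/q}$.
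\end{enumerate}
\end{theorem}

We turn to singular integrals. Here $|x|$ is the maximum norm on $\br^d$. A \emph{modulus of continuity} is a nondecreasing subadditive function $\omega$ on $[0,\infty)$ with $\omega(0)=\omega(0+)=0$. We write
\[
\|\omega\|_{\mathrm{Dini}}:=\int_0^1\omega(t)\frac{\mathrm{d}t}{t},\qquad
\|\omega\|_{\log\log}:=\int_0^1\omega(t)\log\log\frac{e^e}{t}\,\frac{\mathrm{d}t}{t}.
\]

\begin{definition}[Kernel conditions]
Let $k(x,y)\in\cl(E)$, $x\neq y$, be strongly measurable.

(i) The kernel is \emph{$\omega$-standard} if $|k(x,y)|_\cb\leq C_0|x-y|^{-d}$ and, for $|x-x'|\leq\frac12|x-y|$,
\[
|k(x,y)-k(x',y)|_\cb+|k(y,x)-k(y,x')|_\cb\leq\omega\Big(\frac{|x-x'|}{|x-y|}\Big)|x-y|^{-d}.
\]

(ii) The \emph{Schur norm} of a kernel $\kappa$ is
\[
\sch{\kappa}:=\max\Big\{\esssup_x\int|\kappa(x,y)|_\cb\ud y,\ \esssup_y\int|\kappa(x,y)|_\cb\ud x\Big\}.
\]
Let $\chi(z):=\min\{1,(2-2|z|)_+\}$, $\phi(z):=\chi(z)-\chi(2z)$, and $k_j(x,y):=\phi(2^j(x-y))k(x,y)$. Put
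\begin{gather*}
\Omega(j,m):=\sup_{|u|,|v|\leq2^{-m}}\sch{k_j(\cdot+u,\cdot+v)-k_j},\\
H=H(k):=\sup_j\sch{k_j}+\sup_m\sum_{j\leq m}\Omega(j,m).
\end{gather*}
\end{definition}

When (ii) is used without the pointwise bounds of (i), we take $E$ separable or $k$ scalar, so that the integrands are measurable. Lemma \ref{lem:examples} shows that $H<\infty$ for Dini kernels, and for convolution kernels that satisfy H\"ormander's condition and the usual integral size condition.

\begin{definition}[Singular integrals]
Let $\step$ be the span of the indicators of standard dyadic cubes, and let $H(k)<\infty$. A \emph{singular integral} $T$ with kernel $k$ is a bilinear map $(\psi,\varphi)\mapsto\ave{\psi,T\varphi}\in\cl(E)$ on $\step\times\step$ that equals $\iint\psi(x)k(x,y)\varphi(y)\ud y\ud x$ whenever $\psi\varphi=0$. It is \emph{weakly bounded} if $|\ave{1_I,T1_I}|_\cb\leq W|I|$ for all cubes $I$ with $1_I\in\step$.
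\end{definition}

For $\psi\in\step$ with zero integral, put
\[
\ave{\psi,T1}:=\lim_n\ave{\psi,T\varphi_n},\qquad\ave{\psi,T'1}:=\lim_n\ave{\varphi_n,T\psi},
\]
where the $\varphi_n\in\step$ are uniformly bounded and equal to one on $[-n,n]^d$. The limits exist by Lemma \ref{lem:kernel}, and $T^*1$ is the pointwise adjoint of $T'1$. Let $M_b$ denote multiplication by $b$. The paraproduct part of $T$ is
\[
\Pi^\cd_T:=\Pi_{T1}+(\Pi_{T^*1})^*=\sum_m\big(M_{D_m(T1)}\ce_m+\ce_mM_{D_m(T'1)}\big).
\]
Let $\|\Pi_T\|$ be the supremum of $\|\Pi_T^\cd\|$ over the dyadic systems whose cubes have indicators in $\step$. Our main results are the next two theorems.

\begin{theorem}[$T(1)$ theorem with minimal regularity]\label{thm:T1}
Let $T$ be a weakly bounded singular integral with kernel $k$.
\begin{enumerate}
\item[(a)] If $k$ is $\omega$-standard, then
\[
\|T\|\lesssim\|\Pi_T\|+\beta^2\cR\,(C_0+\|\omega\|_{\log\log}+W).
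\]
\item[(b)] If $k$ is scalar, or symmetric in the sense that $k(x,y)=k(y,x)$, or a function of $x-y$, then
\[
\|T\|\lesssim\|\Pi_T\|+\beta^2\cR\,(H+W).
\]
\item[(c)] If $k$ is both scalar and symmetric, then $\|T\|\lesssim\|\Pi_T\|+\beta\,(H+W)$.
\end{enumerate}
\end{theorem}

The hypotheses of the $T(1)$ theorem in \cite{HH} imply $\|\Pi_T\|<\infty$. Indeed, \cite[Theorem 1.6]{HH} states that
\begin{equation}\label{eq:HHpara}
\|\Pi_b\|\lesssim\beta^2\beta_p(\mathcal T)\|b\|_{\BMO_p(\br^d;\mathcal T)}
\end{equation}
for every UMD subspace $\mathcal T\subseteq\cl(E)$. For symmetric kernels, the condition $T1\in\BMO(\br^d;\cl(E))$ is enough \cite{Hyt}.

\begin{theorem}[The iterated logarithm is necessary]\label{thm:sharp}
Let $E$ be any infinite-dimensional UMD space, and let $\|\omega\|_{\log\log}=\infty$. Then, for some $\cb$, there is a weakly bounded singular integral $T$ with an $\omega$-standard kernel and $T1=T^*1=0$ that is unbounded on $L^p(\br^d;E)$.
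\end{theorem}

Thus Li's theorem does not extend to operator-valued kernels, even on Hilbert space. For scalar kernels it extends to every UMD space, by Theorem \ref{thm:T1}(b) and \eqref{eq:HHpara}. We also obtain the following.

\begin{corollary}[UMD extensions of scalar operators]\label{cor:scalar}
Let $T$ be bounded on $L^2(\br^d)$, with norm $\|T\|_2$, and have a scalar kernel $k$ off the diagonal. Then
\[
\|T\|\lesssim\beta^2(\|T\|_2+H),\qquad\text{and}\qquad\|T\|\lesssim\beta\,(\|T\|_2+H)\quad\text{if $k$ is symmetric}.
\]
Here $H$ may be replaced by $C_0+\|\omega\|_{\mathrm{Dini}}$ for an $\omega$-standard kernel, and by $\sup_h\int_{|x|>2|h|}|k(x-h)-k(x)|\ud x$ for a convolution kernel.
\end{corollary}

The power $\beta^2$ is optimal, since Lorist and van Neerven \cite{LvN} have shown that it is attained by the Hilbert transform. The linear bound was proved by Pott and Stoica \cite{PS} for symmetric kernels on the line with H\"older exponent above $1/2$ and $T1=T^*1=0$. For smaller H\"older exponents, a subquadratic bound was derived in \cite{HH}, where the problem of reconciling the two methods was raised. Corollary \ref{cor:scalar} removes all these restrictions. Likewise, Corollary \ref{cor:symshift} removes the exponential factor $2^{\max\{i,j\}/2}$ from the estimate of \cite{PS} for self-adjoint shifts.

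We conclude by describing the method and its sources. We represent $T$ by \emph{blocks}, each of which acts within an interval of generations. The norm of a sum of blocks is controlled by the weighted overlap of these intervals. The proof uses the auxiliary martingale of \cite[Section 3]{HH}, but with a coupling that depends on the operator. The realization of even operators through martingale transforms has precedents in \cite{BB,GMS}. Our expansion of $T$ starts from that of Figiel \cite{Figiel}, and as in \cite{GH} we average over dyadic systems after extracting the paraproducts. Grouping the generations into intervals of doubling length, with corrections by paraproducts that have bounded symbols, is also the idea of Li's proof \cite{Li}. In the operator-valued case these corrections are triangular truncations. They produce the iterated logarithm, and Theorem \ref{thm:sharp} builds on Mei's example \cite{Mei} of such a paraproduct.

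Two questions about scalar kernels are not settled here. We do not know whether scalar shifts are bounded independently of the complexity on every UMD space. We also do not treat H\"ormander's condition for general non-convolution kernels, since in $H(k)$ the suprema over $x$ and $y$ are taken separately at each scale.

\section{Preliminaries}

\subsection{Martingales and decoupling}
We use the following facts from \cite[Volumes I and II]{HNVW}, along with Kahane's contraction principle and the Kahane--Khintchine inequality. We have $\beta_{p'}(E^*)=\beta\geq\max\{p,p'\}-1$. Martingale transforms with predictable scalar multipliers of modulus at most one have norm at most $2\beta$. UMD spaces are $K$-convex. Hence adjoints of $R$-bounded families are $R$-bounded, and $E^*$ has type $q'$ and cotype $t'$ if $E$ has type $t$ and cotype $q$.

Throughout, the letters $\eps$ denote independent random signs, and $y_S$ denotes a uniformly distributed random point of the cube $S$. All these variables are independent. The $L^p$ norm of a random function includes the expectation.

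\begin{lemma}[Decoupling {\cite[Theorem 3.1]{HH}}]\label{lem:dec}
Let $\mathcal S$ be a finite family of dyadic cubes. For each $S\in\mathcal S$, let $f_S$ be a dyadic step function that is supported on $S$, has zero integral, and is constant on every $S'\in\mathcal S$ with $S'\subsetneq S$. Then
\[
\Big\|\sum_S\eps_S1_S(x)f_S(y_S)\Big\|_p\leq\beta\Big\|\sum_Sf_S\Big\|_p.
\]
\end{lemma}

\subsection{Kernel estimates}
We identify a kernel of finite Schur norm with its integral operator. Composition with $\ce_m$, on either side, does not increase the Schur norm. We write $[U]_m$ for the kernel of $\ce_mU\ce_m$. Note that $k=\sum_jk_j$, that $k_j$ vanishes unless $2^{-j-2}<|x-y|<2^{-j}$, and that $\Omega(j,m)$ is nonincreasing in $m$.

\begin{lemma}[Consequences of the integral condition]\label{lem:kernel}
Let $I$ and $J$ be cubes of side length $2^{-m}$, and let $j\leq m$.
\begin{enumerate}
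\item[(a)] We have $\sch{k_j-[k_j]_m}\leq4^d\Omega(j,m)$.
\item[(b)] If $I$ and $J$ are disjoint and touch, then $\int_I\int_J|k|_\cb\lesssim H|I|$.
\item[(c)] If $\psi\in\step$ is supported on $I$ and has zero integral, then
\[
\int\Big|\int\psi(x)k_j(x,y)\ud x\Big|_\cb\ud y\leq2^d\Omega(j,m)\|\psi\|_1,
\]
and the same holds with the roles of $x$ and $y$ interchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), integrate the inequality
\[
|(k_j-[k_j]_m)(x,y)|_\cb\leq2^{2md}\iint_{|u|,|v|\leq2^{-m}}|k_j(x+u,y+v)-k_j(x,y)|_\cb\ud u\ud v.
\]
For (c), subtract from $k_j(x,y)$ its average over $x\in I$ and argue in the same way. In (b), only the $k_l$ with $l\geq m-3$ contribute, and only through points $x$ within distance $2^{-l}$ of $\partial I$. Thus the integral is $\lesssim\sum_{l\geq m-3}H2^{m-l}|I|$.
\end{proof}

\begin{lemma}[Dini and H\"ormander kernels]\label{lem:examples}
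\leavevmode
\begin{enumerate}
\item[(a)] If $k$ is $\omega$-standard, then $\Omega(j,j+n)\lesssim\omega(2^{-n})+C_02^{-n}$ for $n\geq0$. Hence $H\lesssim C_0+\|\omega\|_{\mathrm{Dini}}$.
\item[(b)] For a convolution kernel $k(x-y)$, we have $H\lesssim H_0+H_1$, where
\[
H_0:=\sup_r\int_{r\leq|x|\leq2r}|k|_\cb,\qquad H_1:=\sup_h\int_{|x|>2|h|}|k(x-h)-k(x)|_\cb\ud x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $n\leq5$, use $\sch{k_j}\lesssim C_0$. For $n>5$, the difference $k_j(x+u,y+v)-k_j(x,y)$ vanishes unless $|x-y|\eqsim2^{-j}$. Changing one variable at a time and using that $\phi$ is Lipschitz, we bound it by a multiple of $2^{jd}(\omega(2^{-n})+C_02^{-n})$.

(b) The function $\delta_j(h):=\int|k_j(x-h)-k_j(x)|_\cb\ud x$ satisfies $\delta_j(h)\leq\delta_j(h')+\delta_j(h-h')$. Averaging over $|h'|\leq2^{1-m}$ shows that $\Omega(j,m)$ is at most a constant times the average of $\delta_j$ over $|h|\leq2^{2-m}$. For such $h$ and $j\leq m-6$,
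\[
\delta_j(h)\lesssim\int_{|x|>2|h|}\phi(2^jx)|k(x-h)-k(x)|_\cb\ud x+2^j|h|H_0 .
\]
These bounds have sum $\lesssim H_1+H_0$. Each of the six remaining terms is $\lesssim H_0$.
\end{proof}

\subsection{Colouring intervals}
An interval of generations is a finite set $[a,b):=\{a,\dots,b-1\}$ of integers. The \emph{overlap} of finitely many intervals $B_\nu$ with weights $\lambda_\nu\geq0$ is $\sup_m\sum_{\nu:m\in B_\nu}\lambda_\nu$. The next lemma is the usual greedy colouring of an interval graph.

\begin{lemma}[Reduction to disjoint intervals]\label{lem:colour}
Let the overlap be $\Lambda$. Let $U_\nu$ be operators such that $\|\sum_{\nu\in\mathcal N}U_\nu\|\leq C$ whenever the intervals $B_\nu$, $\nu\in\mathcal N$, are pairwise disjoint. Then $\|\sum_\nu\lambda_\nu U_\nu\|\leq C\Lambda$.
\end{lemma}

\begin{proof}
Order the intervals by their left endpoints. Successively choose sets $Z_\nu\subseteq[0,\Lambda]$ of measure $\lambda_\nu$ that avoid the sets chosen for the earlier intervals meeting $B_\nu$. There is room for this, because all those intervals contain $\min B_\nu$. Now $\sum_\nu\lambda_\nu U_\nu=\int_0^\Lambda\sum_{\nu:z\in Z_\nu}U_\nu\ud z$, and each inner sum involves disjoint intervals.
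\end{proof}

\section{Decoupling of a sum of blocks}

For $B=[a,b)$, let $P_B:=\ce_b-\ce_a$. A \emph{block on $B$} is an operator $V=P_BVP_B$ whose kernel has finite Schur norm and is supported in $\bigcup_{Q\in\cd_a}Q\times Q$.

\begin{theorem}[Sums of blocks are controlled by their overlap]\label{thm:blocks}
Let $V_\nu$ be finitely many blocks on intervals $B_\nu$. Let $\Lambda$ be the overlap of these intervals with the weights $\sch{V_\nu}$. Then
\[
\Big\|\sum_\nu V_\nu\Big\|\lesssim\beta^2\cR\,\Lambda .
\]
If all the kernels are scalar and symmetric, then $\|\sum_\nu V_\nu\|\lesssim\beta\Lambda$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:colour}, we may assume that the intervals are disjoint and $\sch{V_\nu}\leq1$. After filling the gaps with zero blocks, we have $B_\nu=[m_{\nu-1},m_\nu)$ for $\nu=1,\dots,n$. The sum acts separately on each cube of $\cd_{m_0}$. We work on one of them, with normalized measure.

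Fix $Q\in\cd_{m_{\nu-1}}$, and let $I,J$ range over its subcubes in $\cd_{m_\nu}$. On $I$ we have $V_\nu f=\sum_J\alpha(I,J)\ave f_J$, where
\[
\sum_J\alpha(I,J)=0,\qquad\sum_J|\alpha(I,J)|_\cb\leq1,\qquad\sum_I|\alpha(I,J)|_\cb\leq1 .
\]
Increase the diagonal entries of the matrix $\frac12(|\alpha(I,J)|_\cb+|\alpha(J,I)|_\cb)$ to obtain a symmetric stochastic matrix $\mu$. Then $\theta(I,J):=\alpha(I,J)/\mu(I,J)\in2\cb$, with $0/0:=0$.

Let $x$ be a uniformly distributed point, and let $Q_\nu\in\cd_{m_\nu}$ contain $x$. Given $x$, choose the cubes $Q'_\nu$ independently, with the laws $\mu(Q_\nu,\cdot)$. Put
\[
d_\nu:=\ave f_{Q_\nu}-\ave f_{Q_{\nu-1}},\qquad d'_\nu:=\ave f_{Q'_\nu}-\ave f_{Q_{\nu-1}},\qquad\theta_\nu:=\theta(Q_\nu,Q'_\nu),
\]
and $u_\nu:=\frac12(d_\nu+d'_\nu)$, $v_\nu:=\frac12(d_\nu-d'_\nu)$. Let $\mathcal G_\nu$ be generated by the $Q_l,Q'_l$ with $l\leq\nu$. Let $\mathcal G_{\nu-1/2}$ be generated by $\mathcal G_{\nu-1}$ and the unordered pair $\{Q_\nu,Q'_\nu\}$.

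Given $\mathcal G_{\nu-1}$, the pair $(Q_\nu,Q'_\nu)$ is exchangeable and has uniform marginals. Hence $u_1,v_1,u_2,v_2,\dots$ is a martingale difference sequence for $\mathcal G_{1/2},\mathcal G_1,\mathcal G_{3/2},\dots$. Its sum is $(\ce_{m_n}-\ce_{m_0})f(x)$, which has norm at most $2\|f\|_p$. Since the rows of $\alpha$ sum to zero,
\begin{equation}\label{eq:blockrep}
V_\nu f(x)=\be[\theta_\nu d'_\nu\mid x]=-2\,\be[\theta_\nu v_\nu\mid x].
\end{equation}
The first identity and $V_\nu=P_{B_\nu}V_\nu$ give
\[
\Big\langle g,\sum_\nu V_\nu f\Big\rangle=\be\Big\langle\sum_\nu\eps_\nu P_{B_\nu}g(x),\sum_\nu\eps_\nu\theta_\nu(u_\nu-v_\nu)\Big\rangle .
\]
We apply H\"older's inequality, remove the $\theta_\nu$ by $R$-boundedness, and use the UMD property once in each factor. This gives the bound $8\beta^2\cR\|f\|_p\|g\|_{p'}$.

If the kernels are scalar and symmetric, then $\theta_\nu$ is a $\mathcal G_{\nu-1/2}$-measurable scalar of modulus at most $2$. Thus $\sum_\nu\theta_\nu v_\nu$ is a martingale transform of our sequence. The linear bound follows from the second identity in \eqref{eq:blockrep}.
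\end{proof}

\begin{corollary}[Symmetric shifts depend linearly on the UMD constant]\label{cor:symshift}
Let $S=S^{ji}$ have scalar kernels, and let $S'$ be its transpose. Then $\|S+S'\|\lesssim(1+\max\{i,j\})\beta$.
\end{corollary}

\begin{proof}
The terms of $S+S'$ with $K\in\cd_m$ form a symmetric block on the interval $[m,m+1+\max\{i,j\})$, with Schur norm at most $8$.
\end{proof}

\section{The exact growth of dyadic shifts}

\begin{proof}[Proof of Theorem \ref{thm:shift}(a)]
In this proof the constants may depend on $E$, $t$, and $q$. By duality, we may assume that $i\leq j$. Let $n:=i+1$. Split the finitely many cubes of the shift into classes $\ck_0,\dots,\ck_{n-1}$ according to their generation modulo $n$. Define
\[
f_l:=\sum_{K\in\ck_l}D^i_Kf,\qquad\Phi_lh(x):=\be\Big|\sum_{K\in\ck_l}\eps_K1_K(x)D^i_Kh(y_K)\Big|_E .
\]
Note that $\Phi_lf=\Phi_lf_l$. We have
\[
\ave{g,S^{ji}f}=\be\Big\langle\sum_K\eps_KD^j_Kg,\sum_K\eps_KA_KD^i_Kf\Big\rangle,
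\]
and the first sum has norm $\lesssim\|g\|_{p'}$. In the second sum, write $A_Kh(x)=1_K(x)\,\be\,a_K(x,y_K)h(y_K)$. For fixed $x$, we apply the type inequality to the sum over $l$, and then Jensen's inequality and $R$-boundedness within each class. Together with the Kahane--Khintchine inequality, this yields
\begin{align*}
\Big(\be\Big|\sum_K\eps_KA_KD^i_Kf(x)\Big|_E^p\Big)^{1/p}
&\lesssim\cR\Big(\sum_l\Phi_lf_l(x)^t\Big)^{1/t}\\
&\leq\cR\,n^{1/t-1/q}\Big(\sum_l\Phi_lf_l(x)^q\Big)^{1/q}.
\end{align*}
By cotype and the UMD property,
\[
\Big\|\Big(\sum_l|f_l|_E^q\Big)^{1/q}\Big\|_p\lesssim\Big\|\sum_l\eps_lf_l\Big\|_p\lesssim\|f\|_p.
\]
It remains to prove, with a constant independent of $n$, that
\begin{equation}\label{eq:vv}
\Big\|\Big(\sum_l(\Phi_lf_l)^q\Big)^{1/q}\Big\|_p\lesssim\Big\|\Big(\sum_l|f_l|_E^q\Big)^{1/q}\Big\|_p .
\end{equation}

For $K\in\ck_l$, the function $D^i_Kh$ is constant on all smaller cubes of $\ck_l$. Hence Lemma \ref{lem:dec} and the UMD property give $\|\Phi_lh\|_s\lesssim_s\|h\|_s$ for $1<s<\infty$. The same holds with $\ck_l$ replaced by any subfamily.

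Let $Q$ be a dyadic cube and $x\in Q$. The terms of $\Phi_lh(x)$ with $K\supsetneq Q$ do not depend on $x$, and those with $K\subseteq Q$ depend only on $1_Qh$. Therefore, for some constant $c_Q$,
\[
\ave{|\Phi_lh-c_Q|}_Q\lesssim_s\ave{|h|_E^s}_Q^{1/s}.
\]
Thus the dyadic sharp maximal function of $\Phi_lh$ is $\lesssim_s(M|h|_E^s)^{1/s}$, where $M$ is the Hardy--Littlewood maximal operator.

Given a Muckenhoupt weight $w\in A_q$, choose $s>1$ with $w\in A_{q/s}$. Since $\Phi_lh$ is bounded and compactly supported, the weighted Fefferman--Stein inequality gives $\|\Phi_lh\|_{L^q(w)}\lesssim\|h\|_{L^q(w;E)}$. The constant depends on $w$ only through $[w]_{A_q}$. Now \eqref{eq:vv} follows from the vector-valued form of Rubio de Francia's extrapolation theorem \cite{CMP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shift}(b)]
Let $n:=\min\{i,j\}$, and let $I,J$ range over the cubes of $\cd_n$ in $[0,1)^d$. For $I\neq J$, let $l(I,J)\in[0,n)$ be the generation of their least common ancestor $I\vee J$. Consider the spaces $X=\ell^t_J(\ell^q_l)$ and $Y=\ell^q_I(\ell^t_l)$, where $0\leq l<n$, with unit vectors $e_{J,l}$ and $e'_{I,l}$. They are coordinate subspaces of the two summands of $E$. Define
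\[
U_{IJ}z:=z(J,l)\,e'_{I,l},\qquad l=l(I,J),\quad z\in X,
\]
and extend $U_{IJ}$ by zero to $E$.

We check that this family has $R$-bound $\lesssim_{t,q}1$. In these lattices, random sums are comparable to square functions. Take vectors $z_\nu\in X$ and pairs $(I_\nu,J_\nu)$. Let $c_{IJ}^2$ be the sum of $|z_\nu(J,l(I,J))|^2$ over those $\nu$ with $(I_\nu,J_\nu)=(I,J)$. Then
\[
\Big\|\Big(\sum_\nu|U_{I_\nu J_\nu}z_\nu|^2\Big)^{1/2}\Big\|_Y
\leq\|c\|_{\ell^q_I(\ell^t_J)}
\leq\|c\|_{\ell^t_J(\ell^q_I)}
\leq\Big\|\Big(\sum_\nu|z_\nu|^2\Big)^{1/2}\Big\|_X .
\]
The first step uses $\ell^t\subseteq\ell^2$ on each set $\{J:l(I,J)=l\}$. The second is Minkowski's inequality. The third uses $\ell^2\subseteq\ell^q$ on each set $\{I:l(I,J)=l\}$.

Let $\rho_m=D_m\rho_m$ be a function with values $\pm1$. For a cube $K\subseteq[0,1)^d$ of generation $l<n$, put
\[
a_K(x,y):=\rho_{l+j}(x)\rho_{l+i}(y)U_{IJ}\qquad\text{if }x\in I,\ y\in J,\ I\vee J=K,
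\]
and put $a_K:=0$ in all other cases. Let $f:=\sum_J1_J\sum_l\rho_{l+i}e_{J,l}$. Since $i,j\geq n$, we find that
\[
S^{ji}f=(1-2^{-d})\sum_I1_I\sum_l\rho_{l+j}e'_{I,l}.
\]
On $[0,1)^d$, we thus have $|f|_E=n^{1/q}$ and $|S^{ji}f|_E\geq\frac12n^{1/t}$.
\end{proof}

\section{Estimates for truncated and symmetric paraproducts}

For an interval $B=[a,b)$ and a function $r$ with $\|r\|_\infty:=\esssup|r|_\cb<\infty$, define
\begin{align*}
\Delta_B(r)&:=\sum_{m\in B}M_{D_mr}(\ce_m-\ce_a)=\sum_{a\leq l<m<b}D_mM_rD_l,\\
\Delta'_B(r)&:=\sum_{m\in B}(\ce_m-\ce_a)M_{D_mr}=\sum_{a\leq l<m<b}D_lM_rD_m .
\end{align*}

\begin{lemma}[Triangular truncations as sums of blocks]\label{lem:tri}
\leavevmode
\begin{enumerate}
\item[(a)] If $\#B\leq2^s$, then $\Delta_B(r)$ and $\Delta'_B(r)$ are sums of blocks on subintervals of $B$, with overlap at most $4s\|r\|_\infty$.
\item[(b)] The operator $\Delta_B(r)+\Delta'_B(r)$ is a sum of symmetric blocks on subintervals of $B$, with overlap at most $8\|r\|_\infty$.
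\end{enumerate}
\end{lemma}

\begin{proof}
For intervals $B',B''\subseteq B$, the operator $P_{B'}M_rP_{B''}$ is a block on $B$ with Schur norm at most $4\|r\|_\infty$. For (a), bisect $B$ into $B^-<B^+$ and iterate the identity
\[
\Delta_B(r)=P_{B^+}M_rP_{B^-}+\Delta_{B^-}(r)+\Delta_{B^+}(r).
\]
The case of $\Delta'_B$ is the same. For (b), note that
\[
\Delta_B(r)+\Delta'_B(r)=P_BM_rP_B-\sum_{m\in B}D_mM_rD_m.\qedhere
\]
\end{proof}

For scalar symbols, the factor $s$ in (a) can be avoided.

\begin{proposition}[Truncated paraproducts with scalar symbols]\label{prop:scalar}
Let $r_\nu$ be finitely many scalar functions. Let $\Lambda$ be the overlap of intervals $B_\nu$ with the weights $\|r_\nu\|_\infty$. Then
\[
\Big\|\sum_\nu\Delta_{B_\nu}(r_\nu)\Big\|+\Big\|\sum_\nu\Delta'_{B_\nu}(r_\nu)\Big\|\lesssim\beta^2\Lambda .
\]
\end{proposition}

\begin{proof}
By duality, it suffices to treat the first sum. As in the proof of Theorem \ref{thm:blocks}, we may assume that $B_\nu=[m_{\nu-1},m_\nu)$ and $|r_\nu|\leq1$, and work on one cube of $\cd_{m_0}$. We may also take the $r_\nu$ real. For a cube $I$ with generation in $B_\nu$, put $\nu(I):=\nu$ and $\rho_I:=D_Ir_\nu$, and let $\hat I\in\cd_{m_{\nu-1}}$ contain $I$. Our operator maps $f$ to
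\[
\sum_I(\ave f_I-\ave f_{\hat I})\rho_I.
\]
Moreover, $\|\rho_I\|_\infty\leq2$, and orthogonality gives
\begin{equation}\label{eq:carleson}
\sum_{I\subseteq S,\ \nu(I)=\nu(S)}\|\rho_I\|_\infty^2|I|\leq2^d|S| .
\end{equation}

We define stopping cubes recursively. Every $\hat I$ is a stopping cube. If $S$ is a stopping cube, then so are the maximal $S'\subsetneq S$ with
\[
\nu(S')=\nu(S)\qquad\text{and}\qquad\sum_{S'\subsetneq I\subseteq S}\|\rho_I\|_\infty^2>2^{d+1}.
\]
Let $G_S$ be the part of $S$ outside these cubes $S'$. By \eqref{eq:carleson}, we have $|G_S|\geq\frac12|S|$. The sets $G_S$ with a given value of $\nu(S)$ are pairwise disjoint.

Let $\pi(I)$ be the least stopping cube containing $I$, and put $P_S:=\sum_{\pi(I)=S}D_I$. By construction,
\begin{equation}\label{eq:stop}
\sum_{\pi(I)=S}\|\rho_I\|_\infty^21_I\leq2^{d+1}+4,\qquad|P_Sr_{\nu(S)}|\leq2 .
\end{equation}
If $\pi(I)=S$, then $\ave f_I-\ave f_{\hat I}=\ave{P_Sf}_I+(\ave f_S-\ave f_{\hat S})$. Hence the pairing with $g$ equals $\Sigma_1+\Sigma_2$, where
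\begin{align*}
\Sigma_1&:=\sum_I\Big\langle\int\rho_ID_Ig,\ \ave{P_{\pi(I)}f}_I\Big\rangle,\\
\Sigma_2&:=\sum_S\Big\langle\int P_Sr_{\nu(S)}\,P_Sg,\ \ave f_S-\ave f_{\hat S}\Big\rangle .
\end{align*}

For $\Sigma_1$, consider the Riesz products
\[
\xi_S(x):=\operatorname{Im}\prod_{\pi(I)=S}\big(1+\sqrt{-1}\,\eps_I1_I(x)\rho_I(y_I)\big).
\]
Fix $x$ and the points $y_I$. As functions of the signs, the $\xi_S$ are independent and symmetrically distributed. They are $\lesssim1$ in modulus, by \eqref{eq:stop}. The mean of $\eps_I\xi_S$ is $1_I(x)\rho_I(y_I)$ if $\pi(I)=S$, and zero otherwise. Therefore
\[
\Sigma_1=\be\int\Big\langle\sum_I\eps_I1_I(x)D_Ig(y_I),\ \sum_S\xi_S(x)P_Sf(x)\Big\rangle\ud x .
\]
The first sum has norm $\lesssim\beta\|g\|_{p'}$ by Lemma \ref{lem:dec}. By the contraction principle, the second has norm $\lesssim\|\sum_S\eps_SP_Sf\|_p\lesssim\beta\|f\|_p$.

For $\Sigma_2$, note that $\ave f_S-\ave f_{\hat S}=P_{B_{\nu(S)}}f-P_Sf$ on $G_S$. Hence
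\[
\Sigma_2=\be\int\sum_S\frac{|S|}{|G_S|}1_{G_S}(x)\,P_Sr_{\nu(S)}(y_S)\,\big\langle P_Sg(y_S),\,P_{B_{\nu(S)}}f(x)-P_Sf(x)\big\rangle\ud x .
\]
We insert random signs and use \eqref{eq:stop} and the contraction principle. Since each $x$ lies in at most one $G_S$ for each $\nu$, we obtain
\[
|\Sigma_2|\lesssim\Big\|\sum_S\eps_S1_S(x)P_Sg(y_S)\Big\|_{p'}\Big(\Big\|\sum_\nu\eps_\nu P_{B_\nu}f\Big\|_p+\Big\|\sum_S\eps_SP_Sf\Big\|_p\Big).
\]
By Lemma \ref{lem:dec} and the UMD property, this is $\lesssim\beta^2\|g\|_{p'}\|f\|_p$.
\end{proof}

The proof of the next estimate follows \cite{Hyt}, except that Theorem \ref{thm:blocks} saves one factor of $\beta$.

\begin{proposition}[Symmetric paraproducts depend linearly on the UMD constant]\label{prop:sympara}
For a scalar function $b$ in dyadic $\BMO$, and every interval $B$,
\[
\Big\|\sum_{m\in B}(M_{D_mb}\ce_m+\ce_mM_{D_mb})\Big\|\lesssim\beta\|b\|_{\BMO}.
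\]
\end{proposition}

\begin{proof}
Let $f$ and $g$ be step functions with $\|f\|_p=\|g\|_{p'}=1$, and let $B=[a,a')$. The pairing to be estimated is $\int bh$, where
\[
h:=\sum_{m\in B}\big(\ave{D_mg,\ce_mf}+\ave{\ce_mg,D_mf}\big)
\]
with pointwise duality brackets. For $a\leq m\leq a'$,
\[
\ce_mh=\ave{\ce_mg,\ce_mf}-\ave{\ce_ag,\ce_af}-\sum_{a\leq l<m}\ave{D_lg,D_lf}.
\]
For suitable unimodular functions $\vartheta_l$, we have
\[
\sum_{l\in B}\int|\ave{D_lg,D_lf}|=\Big\langle g,\sum_{l\in B}D_lM_{\vartheta_l}D_lf\Big\rangle\lesssim\beta,
\]
by the symmetric case of Theorem \ref{thm:blocks}. Together with Doob's inequality, this gives $\|\sup_m|\ce_mh|\|_1\lesssim\beta$. The dyadic $H^1$--$\BMO$ inequality completes the proof.
\end{proof}

\section{Dyadic representation by blocks}

\subsection{Expanding the dual pairing}
Let $T$ be a weakly bounded singular integral. Let $f\in\step\otimes E$ and $g\in\step\otimes E^*$ be constant on the standard cubes of generation $N$. Take independent, uniformly distributed $\sigma_i\in\{0,1\}^d$, $i\leq N$. Let $\cd_m$ be the standard generation $m$ translated by $\sum_{m<i\leq N}2^{-i}\sigma_i$.

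For each $j<N$, fix \emph{cutting points}
\[
j=a_{j,0}<a_{j,1}<\dots<a_{j,n_j}=N
\]
that do not depend on $\sigma$. Put $B_{j,s}:=[a_{j,s},a_{j,s+1})$ for $0\leq s<n_j$.

\begin{theorem}[Representation by blocks]\label{thm:rep}
We have
\[
\ave{g,Tf}=\be_\sigma\ave{g,\Pi^\cd_Tf}+\lim_{L\to-\infty}\be_\sigma\sum_{L\leq j<N}\ave{g,Z_jf},
\]
where
\[
Z_j=V_j+\sum_s\big(V_{j,s}-\Delta_{B_{j,s}}(r_{j,s})-\Delta'_{B_{j,s}}(c_{j,s})\big).
\]
Here $V_j$ is a block on $[j-1,j+1)$, $V_{j,s}$ is a block on $[j-1,a_{j,s+1})$, and
\[
\sch{V_j}\lesssim H+W,\qquad\sch{V_{j,s}}+\|r_{j,s}\|_\infty+\|c_{j,s}\|_\infty\lesssim\Omega(j,a_{j,s}).
\]
If $k$ is symmetric, then so are the blocks, and $r_{j,s}=c_{j,s}$. If $k$ is a function of $x-y$, then $r_{j,s}=c_{j,s}=0$.
\end{theorem}

\begin{proof}
For a kernel $\kappa$ of finite Schur norm, put
\[
r_\kappa(x):=\int\kappa(x,y)\ud y,\qquad c_\kappa(y):=\int\kappa(x,y)\ud x,
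\]
and
\[
\Gamma_a(\kappa):=\kappa-M_{r_\kappa}\ce_a-\ce_aM_{c_\kappa}.
\]
The map $\Gamma_a$ is linear, and $\sch{\Gamma_a(\kappa)}\leq3\sch\kappa$. If $[\kappa]_a=0$, then $\ce_ar_\kappa=\ce_ac_\kappa=0$. In that case all row and column integrals of $\Gamma_a(\kappa)$ vanish.

\emph{Step 1: Extracting the paraproducts.}
Let $T_{>m}:=T-\sum_{j\leq m}k_j$, where the sum is finite on any pair of test functions. The kernel of $T_{>m}$ vanishes for $|x-y|\geq2^{-m-1}$. Let $I,J\in\cd_{m+1}$ coincide or touch. By weak boundedness and Lemma \ref{lem:kernel}(b),
\begin{equation}\label{eq:near}
|\ave{1_I,T1_J}|_\cb+|\ave{1_I,T_{>m}1_J}|_\cb\lesssim(H+W)|I|,
\end{equation}
since the two pairings differ only through $k_{m-2}$, $k_{m-1}$, and $k_m$. For all other $I,J\in\cd_{m+1}$, the second pairing is zero. Thus
\[
\kappa_m:=[T_{>m}]_{m+1}-[T_{>m}]_m\qquad\text{satisfies}\qquad\sch{\kappa_m}\lesssim H+W .
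\]
By Lemma \ref{lem:kernel}(a), the series
\[
\delta_m:=[T]_{m+1}-[T]_m=\kappa_m+\sum_{j\leq m}\big([k_j]_{m+1}-[k_j]_m\big)
\]
converges in the Schur norm, its $j$th term being $\lesssim\Omega(j,m)$. Testing against the Haar functions of generation $m$ shows that $r_{\delta_m}=D_m(T1)$ and $c_{\delta_m}=D_m(T'1)$. Hence $\delta_m-\Gamma_m(\delta_m)$ is the $m$th term of $\Pi_T^\cd$.

As $L\to-\infty$, the functions $\ce_Lf$ and $\ce_Lg$ are of size $O(2^{Ld})$ and are supported on at most $2^d$ mutually touching cubes of $\cd_L$. So $\ave{\ce_Lg,T\ce_Lf}\to0$ by \eqref{eq:near}. The terms of $\Pi_T^\cd$ with $m\geq N$ do not contribute to the pairing. Therefore
\[
\ave{g,(T-\Pi^\cd_T)f}=\sum_{m<N}\Big\langle g,\Big(\Gamma_m(\kappa_m)+\sum_{j\leq m}\Gamma_m([k_j]_{m+1}-[k_j]_m)\Big)f\Big\rangle .
\]
The operators with index $m$ see only $\ce_{m+1}f$, and $\|\ce_{m+1}f\|_{L^\infty(E)}\lesssim2^{md}\|f\|_1$. Hence these series, and the one for $\Pi_T^\cd$, have summable majorants that do not depend on $\sigma$. We may thus rearrange the right-hand side as the limit, uniform in $\sigma$, of $\sum_{L\leq j<N}\ave{g,\tilde Z_jf}$, where
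\[
\tilde Z_j:=\Gamma_j(\kappa_j)+\sum_{j\leq m<N}\Gamma_m([k_j]_{m+1}-[k_j]_m).
\]

\emph{Step 2: Telescoping.}
For $B_{j,s}=[a,b)$, let $\kappa_{j,s}:=[k_j]_b-[k_j]_a$, and let $r_{j,s}$ and $c_{j,s}$ be its row and column integrals. Then $\sch{\kappa_{j,s}}\lesssim\Omega(j,a)$. Moreover,
\[
r_{j,s}=P_{B_{j,s}}r_{k_j},\qquad c_{j,s}=P_{B_{j,s}}c_{k_j}.
\]
For a convolution kernel, $r_{k_j}$ and $c_{k_j}$ are constant, so that $r_{j,s}=c_{j,s}=0$. In general, writing $\ce_m=\ce_a+(\ce_m-\ce_a)$ gives
\begin{align*}
\sum_{a\leq m<b}\Gamma_m([k_j]_{m+1}-[k_j]_m)
&=\kappa_{j,s}-\sum_{a\leq m<b}\big(M_{D_mr_{j,s}}\ce_m+\ce_mM_{D_mc_{j,s}}\big)\\
&=\Gamma_a(\kappa_{j,s})-\Delta_{B_{j,s}}(r_{j,s})-\Delta'_{B_{j,s}}(c_{j,s}).
\end{align*}

\emph{Step 3: Averaging.}
The kernels $\kappa_j$ and $\kappa_{j,s}$ depend only on $(\sigma_i)_{i>j}$. They are supported on products $Q\times(Q+2^{-j}e)$ with $Q\in\cd_j$ and $e\in\{-1,0,1\}^d$. Given $(\sigma_i)_{i>j}$, two such cubes have the same parent with probability $2^{-n(e)}$, where $n(e)$ is the number of nonzero coordinates of $e$. Define $w_j:=2^{n(e)}$ on the product if they do, and $w_j:=0$ elsewhere.

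For $a\geq j$, the map $\Gamma_a$ is linear and depends only on $(\sigma_i)_{i>j}$. Hence we may replace $\Gamma_j(\kappa_j)$ and $\Gamma_a(\kappa_{j,s})$, where $a=a_{j,s}$, by
\[
V_j:=\Gamma_j(w_j\kappa_j),\qquad V_{j,s}:=\Gamma_a(w_j\kappa_{j,s})
\]
without changing the expectation.

The weight $w_j$ is at most $2^d$ and is constant on products of cubes of $\cd_j$. So $[w_j\kappa_{j,s}]_a=0$, and $V_{j,s}$ has vanishing row and column integrals. Its kernel is supported in $\bigcup_{Q\in\cd_{j-1}}Q\times Q$ and is constant on products of cubes of generation $a_{j,s+1}$. Thus $V_{j,s}$ is a block on $[j-1,a_{j,s+1})$ with the stated norm. The same argument applies to $V_j$.

Finally, let $k$ be symmetric. Then $\ave{\psi,T\varphi}=\ave{\varphi,T\psi}$, as one checks on indicators of equal or disjoint cubes. Since $w_j$ is symmetric, all the constructions above preserve symmetry.
\end{proof}

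\subsection{Estimating the overlap}

\begin{proof}[Proof of Theorem \ref{thm:T1}]
It suffices to bound $\|\sum_{L\leq j<N}Z_j\|$ uniformly in $\sigma$, $L$, and $N$. The blocks $V_j$ have overlap $\lesssim H+W$, so Theorem \ref{thm:blocks} applies to them in all three cases. For the other terms, we choose the cutting points.

(a) Assume that $\|\omega\|_{\log\log}<\infty$, and take $a_{j,s}:=\min\{j+2^s-1,N\}$. Put $\tilde\omega(t):=\omega(t)+C_0t$. By Lemma \ref{lem:examples}(a), we have $\Omega(j,a_{j,s})\lesssim\tilde\omega(2^{1-2^s})$ for $s<n_j$. For fixed $s$, each generation belongs to $[j-1,a_{j,s+1})$ for at most $2^{s+1}$ values of $j$. Also, $\#B_{j,s}\leq2^s$. By Lemma \ref{lem:tri}(a), the terms in question form a sum of blocks with overlap
\[
\lesssim\sum_{s\geq0}2^s(1+s)\,\tilde\omega(2^{1-2^s})\lesssim\sum_{n\geq0}\tilde\omega(2^{-n})\log(2+n)\lesssim C_0+\|\omega\|_{\log\log}.
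\]
Theorem \ref{thm:blocks} gives the claim.

(b), (c) Let $a_{j,s+1}$ be the least $m>a_{j,s}$ such that $\Omega(j,m)\leq\frac12\Omega(j,a_{j,s})$ or $m=N$. The numbers $\Omega(j,a_{j,s})$, $s<n_j$, then decrease geometrically, and $\Omega(j,a_{j,s})\leq2\Omega(j,m)$ for $m\in B_{j,s}$. Consequently,
\[
\sum_{s:\ a_{j,s+1}>m}\Omega(j,a_{j,s})\leq4\Omega(j,m)\qquad\text{for }j\leq m .
\]
For $j=m+1$, this sum is at most $2\Omega(j,j)\leq2H$. So the intervals $[j-1,a_{j,s+1})$ with the weights $\Omega(j,a_{j,s})$ have overlap at most $6H$. The same is then true of their subintervals $B_{j,s}$.

The blocks $V_{j,s}$ are now estimated by Theorem \ref{thm:blocks}. For convolution kernels, the terms $\Delta$ and $\Delta'$ vanish. For scalar kernels, they are estimated by Proposition \ref{prop:scalar}. For symmetric kernels, Lemma \ref{lem:tri}(b) turns them into symmetric blocks with overlap $\lesssim H$. In case (c), all the blocks are therefore scalar and symmetric, and the linear estimate of Theorem \ref{thm:blocks} applies.
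\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scalar}]
The kernel representation extends to touching cubes by Lemma \ref{lem:kernel}(b) and continuity in $L^2$. Clearly $W\leq\|T\|_2$. Let $\psi\in\step$ have zero integral and be supported on a cube $I$ of side length $2^{-m}$. Splitting $1=1_{3I}+1_{(3I)^c}$ and using Lemma \ref{lem:kernel}(c), we get
\[
|\ave{\psi,T1}|+|\ave{\psi,T'1}|\lesssim(\|T\|_2+H)|I|^{1/2}\|\psi\|_2 .
\]
Hence $T1$ and $T'1$ have dyadic $\BMO$ norm $\lesssim\|T\|_2+H$ in each of our dyadic systems. The two estimates now follow from Theorem \ref{thm:T1}, combined with \eqref{eq:HHpara} and Proposition \ref{prop:sympara}, respectively.

The last assertion follows from Lemma \ref{lem:examples}, once we bound $H_0$ for a convolution kernel. Let $\varphi$ be the indicator of $\{|y|\leq r/4\}$, normalized in $L^1$. On $r\leq|x|\leq2r$ we have $k=(k-k*\varphi)+T\varphi$. By the Cauchy--Schwarz inequality, it follows that $H_0\lesssim H_1+\|T\|_2$.
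\end{proof}

\section{The iterated logarithm is necessary}

In this section we prove Theorem \ref{thm:sharp}. The constants may depend on $\omega$. We first construct matrix-valued operators $T_K$ that satisfy the hypotheses uniformly in the size $K$ and whose norms tend to infinity.

\subsection{Decomposing the modulus}
Every modulus of continuity is comparable to a concave one, so we assume that $\omega$ is concave. Let $s_N$ be the slope of its chord over $[4^{-N-1},4^{-N}]$ for $N\geq0$, and let $s_{-1}:=0$. Put $w_N:=4^{-N}(s_N-s_{N-1})\geq0$. By concavity,
\begin{equation}\label{eq:weights}
\sum_{N\geq0}w_N\min\{1,4^Nt\}\leq\omega(t),
\end{equation}
with equality at the points $t=4^{-n}$, $n\geq0$. Hence
\[
\infty=\sum_{n\geq0}\omega(4^{-n})\log(2+n)\lesssim\sum_{N\geq0}w_N(N+1)\log(2+N).
\]
By decreasing the $w_N$, which preserves \eqref{eq:weights}, we can arrange that
\begin{equation}\label{eq:diverge}
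\sum_{N\geq1}Nw_N<\infty,\qquad\sum_{N\geq1}Nw_N\log N=\infty .
\end{equation}
Indeed, suppose that the first series diverges. Then we keep only disjoint finite sets of indices, the $l$th of which lies in $\{\log N\geq2^l\}$, and rescale the weights so that this set contributes $2^{-l}$ to the first series.

\subsection{The matrix-valued operators}
On the Euclidean space $\mathbb C^K$, let $\mathsf h$ be the matrix with entries $1/(n-n')$ off the diagonal and zero on it. By Hilbert's inequality, $\|\mathsf h\|\leq\pi$. Let $P_{j,N}$ be the coordinate projection onto the indices in $(j,j+N]$. For $0\leq j<K$, put
\[
G_j:=\sum_{N\geq1}w_NP_{j,N}\mathsf hP_{j,N},\qquad F:=\sum_{0\leq j<K}G_j .
\]
The matrix $F$ is antisymmetric, and for $n>n'$,
\begin{equation}\label{eq:F}
F(n,n')=\sum_{N\geq1}w_N\frac{\min\{n',(N-(n-n'))_+\}}{n-n'} .
\end{equation}
Let $F_n$ consist of those entries of $F$ whose larger index is $n$. By \eqref{eq:diverge} and \eqref{eq:F}, the rows of $F$ are uniformly bounded in $\ell^2$, so that $\|F_n\|\lesssim1$.

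Let $\varphi$ be an even Schwartz function with $\hat\varphi(\xi)=1$ for $|\xi|\leq1$ and $\hat\varphi(\xi)=0$ for $|\xi|\geq2$. Put $\varphi_j(x):=4^{jd}\varphi(4^jx)$. Let $U(x)$ be the diagonal matrix with entries $\exp(2\pi\sqrt{-1}\,4^nx_1)$, $1\leq n\leq K$. Define
\[
\gamma_j(x):=U(x)(F_{j+1}-G_j)U(x)^{-1},\qquad T_Kf:=\sum_{0\leq j<K}\gamma_j\cdot(\varphi_j*f).
\]
We check the hypotheses of the $T(1)$ theorem in the operator norm, uniformly in $K$.

\emph{Kernel estimates.}
On the coordinates up to $j+N$, the matrix $U$ has Lipschitz constant $\lesssim4^{j+N}$. By \eqref{eq:weights} and the inequality $\min\{1,t\}\lesssim\omega(t)$, it follows that
\[
\|\gamma_j(x)\|\lesssim1,\qquad\|\gamma_j(x)-\gamma_j(x')\|\lesssim\omega(4^j|x-x'|).
\]
The kernel of $T_K$ is $\sum_j\gamma_j(x)\varphi_j(x-y)$. Write $r=|x-y|$, and let $h\leq r/2$ be the size of an increment in $x$ or in $y$. The kernel is $\lesssim\sum_j4^{jd}(1+4^jr)^{-d-2}\lesssim r^{-d}$. Since $\omega(st)\leq(1+s)\omega(t)$, its increment is
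\[
\lesssim\sum_j\omega(4^jh)\,4^{jd}(1+4^jr)^{-d-2}\lesssim\omega(h/r)\,r^{-d}.
\]

\emph{Cancellation.}
Since $\sum_jF_{j+1}=F=\sum_jG_j$, we have $T_K1=\sum_j\gamma_j=0$. Every frequency of $\gamma_j$ has the form $\pm(4^n-4^{n'})e_1$ with $n>n'$ and $n>j$. So it has modulus at least $3\cdot4^j$. Hence $\varphi_j*\gamma_j=0$, and $T_K^*1=0$.

\emph{Weak boundedness.}
Let $I$ be a cube of side length $\ell$. If $4^j\ell\leq1$, then $\|\int_I\gamma_j\cdot(\varphi_j*1_I)\|\lesssim(4^j\ell)^d|I|$. If $4^j\ell>1$, then $\varphi_j*\gamma_j=0$ gives
\[
\Big\|\int_I\gamma_j\cdot(\varphi_j*1_I)\Big\|=\Big\|\int_{I^c}\gamma_j\cdot(\varphi_j*1_I)\Big\|\lesssim(4^j\ell)^{-1}|I| .
\]
Both bounds are summable in $j$.

\emph{The lower bound.}
Let $v:=K^{-1/2}(1,\dots,1)$, and let $P_{\leq j}$ project onto the first $j$ coordinates. Then $\varphi_j*(Uv)=UP_{\leq j}v$ and $G_jP_{\leq j}=0$. Therefore
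\[
T_K(Uv)=U\sum_jF_{j+1}P_{\leq j}v=UF^-v,
\]
where $F^-$ is the strictly lower triangular part of $F$. The matrices $U(x)$ are unitary, and the $\varphi_j$ are Schwartz functions. Testing on $1_{[-R,R)^d}Uv$ and letting $R\to\infty$, we see that the norm of $T_K$ on $L^p(\br^d;\mathbb C^K)$ satisfies
\[
\|T_K\|\geq|F^-v|\geq\frac1K\sum_{n>n'}F(n,n').
\]
By \eqref{eq:F}, Fatou's lemma, and \eqref{eq:diverge},
\[
\liminf_{K\to\infty}\|T_K\|\geq\sum_{N\geq1}w_N\sum_{1\leq l<N}\frac{N-l}{l}\geq\sum_{N\geq1}Nw_N(\log N-1)=\infty .
\]

\subsection{Transferring the example to $E$}
An infinite-dimensional $K$-convex space contains uniformly complemented, uniformly Euclidean subspaces of every finite dimension \cite{FT}. Choose $K_n$ with $\|T_{K_n}\|\geq3^n$. Choose uniformly bounded maps $\iota_n:\mathbb C^{K_n}\to E$ and $\varpi_n:E\to\mathbb C^{K_n}$ such that $\varpi_n\iota_n$ is the identity. If $E$ is real, we regard $\mathbb C^{K_n}$ as a real space.

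Bounded families of operators on a Hilbert space are $R$-bounded. Hence, for any fixed $C$, the strong closure $\cb$ of
\[
\Big\{\sum_n2^{-n}\iota_nV_n\varpi_n:\ \|V_n\|\leq C\Big\}
\]
is $R$-bounded and absolutely convex. For $C$ large enough and every $c$ in the unit ball of $\ell^\infty$, the singular integral
\[
T^{(c)}:=\sum_nc_n2^{-n}\iota_nT_{K_n}\varpi_n
\]
has an $\omega$-standard kernel, is weakly bounded, and satisfies $T^{(c)}1=(T^{(c)})^*1=0$. For step functions $f$ and $g$, the pairing $\ave{g,T^{(c)}f}$ is continuous in $c$.

If every $T^{(c)}$ were bounded on $L^p(\br^d;E)$, the closed graph theorem would therefore give $\sup_n2^{-n}\|\iota_nT_{K_n}\varpi_n\|<\infty$. This contradicts $\|T_{K_n}\|\geq3^n$, and Theorem \ref{thm:sharp} is proved. \qed

\end{document}
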